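# Propagation of smallness for gradients and a polynomial bound for critical sets of elliptic equations

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $n\ge3$ and $k=n-2$. Let $A$ be a real symmetric matrix function on $B_1\subset\mathbb R^n$ with $\Lambda^{-1}\le A\le\Lambda$ and $\operatorname{Lip}A\le\Lambda$. Let $u$ be a nonconstant real solution of $\operatorname{div}(A\nabla u)=0$ with bounded gradient. Put
$$\mathcal N=2+\log\frac{\sup_{B_1}|\nabla u|}{\sup_{B_{1/2}}|\nabla u|},\qquad \mathcal C=\{\nabla u=0\}.$$
Write $\mathcal H^s_\infty$ for Hausdorff content.

**Theorem A.** For every $s>n-2$ there are $C,c>0$, depending only on $n,\Lambda,s$, such that
$$\mathcal H^s_\infty\Big\{x\in B_{1/2}:|\nabla u(x)|<e^{-T\mathcal N}\sup_{B_1}|\nabla u|\Big\}\le Ce^{-cT}\qquad(T>0).$$
Consequently, if $E\subset B_{1/2}$ and $\mathcal H^s_\infty(E)\ge m>0$, then for some $\gamma=\gamma(n,\Lambda,s,m)\in(0,1)$,
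$$\sup_{B_{1/2}}|\nabla u|\le e^2\Big(\sup_E|\nabla u|\Big)^{\gamma}\Big(\sup_{B_1}|\nabla u|\Big)^{1-\gamma}.$$

**Theorem B.** There are $\alpha=\alpha(n)$ and $C=C(n,\Lambda)$ such that, for $0<r<1$, the set $\mathcal C\cap B_{1/2}$ is covered by $C\mathcal N^\alpha r^{2-n}$ balls of radius $r$. In particular,
$$\mathcal H^{n-2}(\mathcal C\cap B_{1/2})\le C\mathcal N^\alpha .$$

**Corollary.** Let $\Delta\varphi+\lambda\varphi=0$, $\varphi\not\equiv0$, $\lambda\ge1$, on a closed smooth Riemannian $n$-manifold $M$. Then $\mathcal H^{n-2}\{\varphi=|\nabla\varphi|=0\}\le C_M\lambda^{\alpha'}$ with $\alpha'=\alpha'(n)$.

The corollary follows by applying Theorem B in charts to $\varphi(x)e^{\sqrt\lambda t}$, for which $\mathcal N\le C\sqrt\lambda$ by [DF].

### Previous results

Logunov and Malinnikova [LM2] proved propagation of smallness for gradients when $s>n-1-c_n$, with a small $c_n>0$. They conjectured it for all $s>n-2$. This range is optimal, as $u=x_1x_2$ shows. The conjecture was proved in the plane by Zhu [Z] and Foster [F], and for harmonic functions by Foster and Gallegos [FG]. For Lipschitz coefficients, [FG] obtains a weaker, non-Hölder modulus. Theorem A proves the conjecture.

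Lin [Li] conjectured a quadratic bound in the frequency for singular sets. For critical sets of harmonic functions, Shen and Zhuge [SZ] recently proved the bound $C\mathcal N^2\log^2\mathcal N$, and the sharp bound is due to Foster, Greilhuber, Jiang and Wang [FGJW]. For Lipschitz or even $C^\infty$ coefficients, the best bound I know is $C^{\mathcal N^2}$, due to Naber and Valtorta [NV1]. Theorem B replaces it by a polynomial. It is the analogue for critical sets of Logunov's nodal bound [Lo]. I do not obtain the exponent $2$.

### Method

The starting point is the combinatorial idea of [LM1]. One subdivides, counts the pieces that retain a fixed proportion of the doubling index, and iterates. The count must be independent of the size of the index. Here we prove such a count in codimension two (Lemma 3.2), using Carleman weights that are small perturbations of $\log|x|$; compare [H], [KSU].

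The bookkeeping in Section 4 is related to the quantitative stratification of [CNV]. For Theorem B we also use the principle of [NV2] that frequency drops control squared flatness, the parametrization theorem of David and Toro [DT], and a recursion in the index as in [Lo]. The main point is that squared flatness is controlled by the *relative* frequency drop.

## 2. Frequency, pinching and contact

A *plane* is an affine $k$-plane. Constants depend only on $n$ unless stated otherwise. We use the following consequence of greedy selection. If a subset of $B_1$ is not within distance $\lambda$ of any affine $(m-1)$-space, it contains points $x_0,\dots,x_m$ such that the matrix $(x_i-x_0)$ has least singular value at least $c\lambda^m$.

Call $u$ *normalized* if it solves the equation in $B_{20}$ with $|A-\mathrm{Id}|\le\varepsilon$ and $\operatorname{Lip}A\le\varepsilon$, where $\varepsilon$ is small. We then use centres in $B_2$ and radii at most $10$.

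Given $x$, set $U(y)=u(x+A(x)^{1/2}y)-u(x)$. Let $\tilde A$ be the transformed matrix, so $\tilde A(0)=\mathrm{Id}$. Define
$$H(x,r)=r^{1-n}\int_{\partial B_r}\frac{\tilde Ay\cdot y}{|y|^2}U^2,\qquad N(x,r)=e^{C\varepsilon r}\,\frac{r^{2-n}\int_{B_r}\tilde A\nabla U\cdot\nabla U}{H(x,r)}.$$
By Garofalo and Lin [GL], for a suitable $C$ the function $N(x,\cdot)$ is nondecreasing, and
$$\tfrac12\log\frac{H(x,s)}{H(x,r)}=\int_r^sN(x,\tau)\frac{d\tau}\tau+O(\varepsilon N(x,s)).\tag{2.1}$$
Since $H(x,r)=O(r^2)$, we have $N\ge1$. We often dilate a small ball to unit size. This preserves the bounds on $A$, and we transport $N$ by the dilation.

For the original solution, the standard three-ball and doubling inequalities give
$$\sup_{B(x,r)}|\nabla u|\ge r^{C\mathcal N}\sup_{B_1}|\nabla u|\qquad(x\in B_{3/4},\ r\le1/8).\tag{2.2}$$
They also bound the frequency at small scales by $C\mathcal N$. Here $C=C(n,\Lambda)$. Thus $B_{1/2}$ is covered by $C\varepsilon^{-n}$ affine images of $B_1$, of size comparable to $\varepsilon$, in each of which $u$ is normalized and $N\le D:=C\mathcal N$. We work in one such chart.

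For $d\ge2$ put
$$\Phi(x,r)=\log\Big(r\sup_{B(x,r)}|\nabla u|\Big),\qquad \phi_x(t)=\frac{\Phi(x,e^t)}d,\qquad \omega_d=\varepsilon+\frac{\log d}d.$$
Interior estimates on balls of radius $r/(4d)$, together with (2.1), give
$$\Phi(x,r)=\tfrac12\log H(x,r)+O(d\omega_d)\qquad\text{if }N(x,2r)\le d.\tag{2.3}$$
Let $h=|x-z|\le R/10$, and suppose $N(x,8R),N(z,8R)\le d$. By inclusion of balls,
$$\Phi(z,3R)-\Phi(z,R)\ge\Phi(x,3R-h)-\Phi(x,R+h).$$
Hence
$$N(z,3R)\ge N(x,R)-Cd\,(h/R+\omega_d).\tag{2.4}$$

From now on, every pinching tolerance $\omega$ is at least $\omega_d$.

**Definition.** A point $x$ is *$\omega$-pinched* on an interval $I$ if $|\phi_x-l_x|\le\omega$ on $I$ for an affine function $l_x$ with slope $a_x\in[1/4,1]$. A vector $y=e^t\theta$, $|\theta|=1$, is an *$\omega$-contact vector* of $x$ if
$$\sup_{[x,x+y]}|\nabla u|\ge e^{-d\omega}\sup_{B(x,|y|)}|\nabla u|.$$

Suppose that $d/4\le N(x,e^t)\le N(x,2e^t)\le d$ on $I$, and that $N(x,e^t)$ varies by at most $wd$ there. By (2.1) and (2.3),
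$$x\text{ is }(w|I|+C\omega_d)\text{-pinched on }I.\tag{2.5}$$

We need two comparisons. First, let $x,z$ be $\omega$-pinched on $[t,t+T+2]$, with $|x-z|\le e^t$. Then
$$|\phi_z(t)-\phi_x(t)|\le C(T+1)\big(|x-z|e^{-t-T}+\omega\big).\tag{2.6}$$
Indeed, inclusion of balls bounds $l_z-l_x$ at $t+T$ and $t+T+1$, and we extrapolate.

Second, let $y=e^t\theta$ be an $\omega$-contact vector of $x$. Let $z$ be $\omega$-pinched on $[t-1,t+1]$, with $|z-x|\le e^t/2$. Then
$$a_ze^{-t}\theta\cdot(z-x)\le\phi_z(t)-\phi_x(t)+C\big(|z-x|^2e^{-2t}+\omega\big).\tag{2.7}$$
Indeed, the closed ball about $z$ of radius $|x+y-z|$ contains $[x,x+y]$. So $\phi_z(\log|x+y-z|)\ge\phi_x(t)-2\omega$, and we expand the logarithm.

## 3. A barrier principle

**Lemma 3.1.** Let $T\ge4$, let $Z=[-T,T]\times S^{n-1}$, and let $G\subset Z$ be closed. Let $\|\psi\|_{C^3(Z)}\le\Theta$ with $\Theta\ge1$. Suppose that on $G$:

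1. $\psi_{tt}+\nabla^2_\theta\psi(\xi,\xi)\le-1$ for every unit vector $\xi$ tangent to the sphere;
2. $\psi\le-1$ when $|t|\le1$, and $\psi\ge1$ when $|t|\ge T-1$.

If $x$ is $\omega$-pinched on $[-T,T]$ and $\omega\le c_T\Theta^{-2}$, then $x$ has a $C_T\Theta\omega$-contact vector $e^t\theta$ with $(t,\theta)\in Z\setminus G$.

*Proof.* Constants may depend on $T$. Take $x=0$, $u(0)=0$ and $l_x(t)=a_xt$. Identify $Z$ with an annulus. Put
$$\tau=a_xd,\qquad\eta=M\omega,\qquad\varphi=t+\eta\psi,\qquad\nu=\nabla\varphi/|\nabla\varphi|.$$
We choose $M$ large and then $c_T$ small. Thus $\|\varphi\|_{C^3}\le C$ and $|\nabla\varphi|\ge c$.

For unit $\xi\perp\nu$, a conformal change of metric multiplies $\nabla^2\varphi(\nu,\nu)+\nabla^2\varphi(\xi,\xi)$ by a positive factor. In the cylinder metric, $\nabla^2\varphi=\eta\nabla^2\psi$ and $\nu=\partial_t+O(\eta\Theta)$. So on $G$ this sum is at most $\eta(-1+C\eta\Theta^2)$. In the Euclidean metric it is therefore at most $-2c\eta$. Set $m=-\nabla^2\varphi(\nu,\nu)-c\eta$.

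For real $v\in H^2$ compactly supported in the annulus, let
$$\mathsf Sv=\operatorname{div}(A\nabla v)+\tau^2(A\nabla\varphi\cdot\nabla\varphi)v,\qquad \mathsf Tv=2A\nabla\varphi\cdot\nabla v+(\Delta\varphi-2m)v.$$
Then $\mathsf Pv:=e^{-\tau\varphi}\operatorname{div}(A\nabla(e^{\tau\varphi}v))=\mathsf Sv+\tau\mathsf Tv+O(\tau|v|)$. Hence
$$\tau^2\|\mathsf Tv\|^2+2\tau\langle\mathsf Sv,\mathsf Tv\rangle\le2\|\mathsf Pv\|^2+C\tau^2\|v\|^2.$$
Integration by parts, which differentiates $A$ only once, gives
$$\begin{aligned}\langle\mathsf Sv,\mathsf Tv\rangle={}&2\int\big(m|\nabla v|^2-\nabla^2\varphi(\nabla v,\nabla v)\big)+2c\eta\tau^2\int|\nabla\varphi|^2v^2\\&+O\Big(\int\varepsilon|\nabla v|^2+\varepsilon\tau^2v^2+|v||\nabla v|\Big).\end{aligned}$$
On $G$ the first integrand is at least $c\eta|\nabla v|^2-C|\partial_\nu v||\nabla v|$. Also $|\partial_\nu v|\le C(|\mathsf Tv|+|v|+\varepsilon|\nabla v|)$. Since $\varepsilon\le\eta/M$ and $\tau\eta\ge(M/4)\log d$, Young's inequality absorbs the errors. We obtain
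$$\|v\|^2\le C\|\mathsf Pv\|^2+C\int_{Z\setminus G}|\nabla v|^2.\tag{3.1}$$

Suppose there is no $2\Theta\eta$-contact vector in $Z\setminus G$. Then
$$e^{-\tau\varphi}(|u|+|\nabla u|)\le Ce^{d\omega-\tau\eta}\le C$$
off $G$. By hypothesis 2, the same bound holds on $G\cap\{|t|\ge T-1\}$. Apply (3.1) to $v=\chi(t)e^{-\tau\varphi}u$, where the cutoff $\chi$ equals $1$ for $|t|\le T-1$. This gives $\|v\|\le Cd$.

Let $y_0$ maximize $|\nabla u|$ on $\overline B_1$. The function $\phi_x(t)-t/d$ is constant for $\log|y_0|\le t\le0$, so pinching forces $\log|y_0|=O(\omega)$. Since $y_0$ is a contact vector, it lies in $G$, and $\psi(y_0)\le-1$. The interior gradient estimate on $B(y_0,1/d)$ now gives
$$\|v\|\ge d^{-C}e^{\tau\eta-d\omega}\ge d^{M/4-1-C}.$$
For large $M$ this is a contradiction. ∎

**Lemma 3.2 (flatness, uniformly in the frequency).** For $\delta,\kappa>0$ there are $L,c,\varepsilon_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$, $L\rho\le1$ and $d\ge1+\kappa$, then
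$$\{z\in B(y,\rho):(1-c)d\le N(z,\rho)\le N(z,L\rho)\le d\}$$
lies within $\delta\rho$ of a plane.

*Proof.* Otherwise the set contains $x_0,\dots,x_{n-1}$ such that the vectors $h_i=(x_i-x_0)/\rho$ span a hyperplane $W$ and
$$\sum_i|\theta\cdot h_i|\ge\delta'|\theta_W|\quad\text{for all }\theta.$$
Here $\delta'=\delta'(\delta)>0$, and the subscript denotes orthogonal projection.

*Large $d$.* On the sphere, let
$$f(\theta)=-\frac4{\delta'}\sum_i\theta\cdot h_i-|\theta_W|^2,\qquad \Omega=\Big\{\theta\cdot h_i\le\frac{\delta'}{16n}\text{ for all }i\Big\}.$$
Since $W$ is a hyperplane, $|\xi_W|^2\ge1-|\theta_W|^2$ for unit $\xi\perp\theta$. So on $\Omega$,
$$\nabla^2f(\xi,\xi)=\frac4{\delta'}\sum_i\theta\cdot h_i-2|\xi_W|^2+2|\theta_W|^2\le-4|\theta_W|-\tfrac32+4|\theta_W|^2\le-\tfrac32 .$$
Thus $\psi=f+t^2/4-\max|f|-2$ satisfies the hypotheses of Lemma 3.1 on $G=[-T,T]\times\Omega$, for some $T=T(\delta)$.

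Let $T'$ be large, and dilate so that $\rho$ is a small constant. For large $L$, (2.5) shows that the $x_i$ are $\omega$-pinched on $[-T-1,T+T'+2]$. Here $\omega$ is as small as we wish if $c$, $\varepsilon_0$ and $1/d$ are small. Lemma 3.1 gives a contact vector of $x_0$ with $\theta\cdot h_i>\delta'/(16n)$ for some $i$. By (2.6) and (2.7),
$$\rho\le C_\delta\big((T'+1)(\rho e^{-T'}+\omega)+\rho^2\big).$$
Choosing $T'$, then $\rho$, then $\omega$, we get a contradiction for all $d\ge d_0(\delta)$.

*Bounded $d$.* Suppose the lemma fails along a sequence with $1+\kappa\le d\le d_0$ and $c,\varepsilon,1/L\to0$. Normalize $\rho=1$, $u(x_0)=0$ and $H(x_0,1)=1$. After translation, a subsequence converges in $C^1_{\rm loc}$ to a nonconstant entire harmonic function $h$.

At each limit point $x_i$, its frequency equals $d_\infty>1$ for all radii $r\ge1$. So $h-h(x_i)$ is homogeneous about $x_i$, of integer degree $d_\infty\ge2$. Subtracting Euler's identities shows that $(x_i-x_0)\cdot\nabla h$ is constant. It vanishes at $x_0$, so it is zero. Thus $h$ depends on one variable and is affine, a contradiction. ∎

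**Lemma 3.3 (contact around a circle).** There is $\gamma_0\in(0,1/100)$ such that the following holds for $0<\gamma\le\gamma_0$. Let $V$ be a linear $k$-space and $\mathbf n\in V^\perp$ a unit vector. Let $x$ be $\omega$-pinched on $[t_0-4,t_0+4]$, with $\omega\le\gamma^9$. Then $x$ has a $\gamma^{-5}\omega$-contact vector $e^t\theta$, $|t-t_0|\le4$, such that
$$|\theta_V|>\gamma^5\qquad\text{or}\qquad|t-t_0|+|\theta-\mathbf n|\le\gamma .$$

*Proof.* Take $t_0=0$. Let $\vartheta$ be the angle in $V^\perp$ measured from $\mathbf n$. The function
$$\psi_0=20\log(\cosh t-\cos\vartheta)-t^2-22$$
has $\Delta_{t,\vartheta}\psi_0=-2$ away from $(0,0)$. It is at most $-3$ for $|t|\le1$ and at least $3$ for $3\le|t|\le4$. Cut it off inside the disc $t^2+\vartheta^2<\gamma^2/16$, so that its $C^3$ norm is at most $\gamma^{-4}$. Put
$$\psi=\chi(|\theta_V|)\psi_0-\gamma^{-4}|\theta_V|^2,$$
where $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,1]$. Then $\|\psi\|_{C^3}\le C\gamma^{-4}$.

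At $\theta_V=0$, the spherical Hessian has eigenvalues $\partial_\vartheta^2\psi_0$ and $-2\gamma^{-4}$, and the first is the larger. Passing to $|\theta_V|\le\gamma^5$ changes $\psi$ and its second derivatives by $O(\gamma)$. So Lemma 3.1 applies with $T=4$ and $G=\{|\theta_V|\le\gamma^5,\ t^2+\vartheta^2\ge\gamma^2/16\}$. ∎

## 4. Proof of Theorem A

There is $\kappa>0$ such that, for small $\varepsilon$,
$$N(z,r)\le1+\kappa\quad\Longrightarrow\quad r|\nabla u(z)|\ge C^{-1}H(z,r)^{1/2}.\tag{4.1}$$
This follows by compactness, since a harmonic function that vanishes at the centre and has frequency at most $1$ is linear.

Write $s=k+2\sigma$. Fix $\delta$ so small that the $\delta$-neighbourhood of a plane in a unit ball is covered by $\delta^{-k-\sigma}$ balls of radius $\delta$. Take $c$ and $\varepsilon$ from Lemma 3.2.

For those $j\ge0$ with $d_j:=(1-c)^jD\ge1+\kappa$, let $l_j(z)\in[0,\infty]$ be the number of integers $i\ge0$ with
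$$(1-c)d_j<N(z,e^{-i})\le d_j.$$
These integers form consecutive blocks. Iterate Lemma 3.2 within each block, using the trivial covering on a bounded number of its scales. We find that the points of $B_1$ with prescribed finite $l_0,\dots,l_{j-1}$ and with $l_j\ge l$ are covered by
$$C^{j+1}e^{(k+\sigma)q}\ \text{ balls of radius }e^{-q},\qquad q=l_0+\dots+l_{j-1}+l.$$
This set has $s$-content at most $C^{j+1}e^{-\sigma q}$. Summing over $l_0,\dots,l_{j-1}$ gives, with a larger $C=C(n,s)$,
$$\mathcal H^s_\infty\{z\in B_1:l_0,\dots,l_{j-1}<\infty,\ l_j\ge l\}\le C^{j+1}e^{-\sigma l}.\tag{4.2}$$

Suppose $|\nabla u(z)|<e^{-TD}H(z,1)^{1/2}$, with $T$ large. If all $l_j(z)$ are finite, apply (4.1) at $r=\exp(-\sum l_j)$, and then (2.1). This gives
$$\sum_j(1-c)^jl_j\ge T-C\ge T/2.$$
So in every case some $j$ satisfies
$$l_j\ge m_j:=\big\lceil\tfrac12(1-\sqrt{1-c})\,T(1-c)^{-j/2}\big\rceil .$$
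Take the first such $j$. By (4.2), the set of these $z$ has content at most
$$\sum_jC^{j+1}e^{-\sigma m_j}\le C'e^{-c'T}.$$

By (2.2) and (2.3), $H(z,1)^{1/2}$ is at least $e^{-C\mathcal N}$ times the original supremum of $|\nabla u|$. Summing over the charts proves the first assertion. For the second, fix $T>1$ with $Ce^{-cT}<m$. Then $\sup_E|\nabla u|\ge e^{-T\mathcal N}\sup_{B_1}|\nabla u|$, which is the claim with $\gamma=1/T$. ∎

## 5. Two quantitative consequences of Lemma 3.3

The next lemma says that pinching of order $\beta^2$ gives flatness of order $\beta$.

**Lemma 5.1.** For all sufficiently small $\eta,\beta_*>0$ there are constants $T_1,c_1>0$ and a power of ten $K\ge10$ with the following property. Let $c_1\beta^2\ge\omega_d$, and put
$$\rho_i=K^{3i}\rho,\qquad\beta_i=K^i\beta,\qquad t_i=\log(\rho_i/\beta_i).$$
Let $i_*\ge1$ satisfy $\beta_*/K<\beta_{i_*}\le\beta_*$. Let $G_i$ consist of the points of $B(y,\rho_i)$ that are $c_1\beta_{i'}^2$-pinched on $[t_{i'},t_{i'}+T_1]$ for all $i\le i'\le i_*$.

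Suppose that for each $0\le i\le i_*$ there is a linear $k$-space $V_i$ such that every point of $(y+V_i)\cap B(y,\rho_i/2)$ is within $2\eta\rho_i$ of $G_i$. Then $G_1$ lies within $CK^4\beta\rho$ of a plane.

*Proof.* We choose $K$, then $T_1$, then $c_1$. The constants $C$ do not depend on these choices. Note that $G_i\subset G_{i+1}$. We prove by downward induction that
$$|\phi_z(t)-\phi_x(t)|\le\beta_i^2\qquad(x,z\in G_i,\ t_i\le t\le t_i+20).\tag{5.1}$$
For $i=i_*$, (2.6) gives the bound $CT_1(\beta_ie^{-T_1}+c_1\beta_i^2)$. This suffices because $\beta_{i_*}>\beta_*/K$.

Assume (5.1) for $i+1$. Write $\rho',\beta',t',V$ for the data of that level, and fix $x\in G_i$. Apply Lemma 3.3 with $\gamma=\gamma_0$ and $\omega=c_1\beta_i^2$, centred at $t_*\in\{t'+8,t'+12\}$. For a resulting contact vector $e^t\theta$, put $p=e^{-t}\theta$. By (2.7) and the induction hypothesis,
$$p\cdot(z-x)\le C\beta'^2\qquad(z\in G_{i+1}).\tag{5.2}$$
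For each unit $v\in V$, some $z\in G_{i+1}$ has $|z-x-\rho'v/4|\le(2\eta+K^{-3})\rho'$. So every vector $p$ satisfying (5.2) obeys
$$|p_V|\le(8\eta+4K^{-3})|p|+C\beta'^2/\rho'.\tag{5.3}$$
In particular $|\theta_V|\le8\eta+4K^{-3}+C\beta_*\le\gamma_0^5$. Thus the second alternative of Lemma 3.3 always holds.

Take $\mathbf n=\pm\mathbf n_1,\pm\mathbf n_2$, where $\mathbf n_1,\mathbf n_2$ is an orthonormal basis of $V^\perp$. Let $\mathcal K$ be the convex hull of the four resulting vectors $p$. Its projection to $V^\perp$ contains the disc of radius $e^{-t_*}/2$ about $0$. All its elements satisfy (5.2). Hence $\mathcal K\cap V\ne\emptyset$, and by (5.3),
$$|p|\le C\beta'^2/\rho'\qquad(p\in\mathcal K\cap V).\tag{5.4}$$

Now let $z\in G_i$, and let $l_x,l_z$ be the affine functions for $[t_i,t_i+T_1]$. Average the four inequalities (2.7) with weights representing a point of $\mathcal K\cap V$. At some $\bar t$ with $|\bar t-t_*|\le\gamma_0$ we obtain
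$$(l_z-l_x)(\bar t)\ge-C\big(\beta'^2\rho_i/\rho'+\rho_i^2e^{-2t'}+c_1\beta_i^2\big)\ge-C(K^{-1}+c_1)\beta_i^2.$$
Using both values of $t_*$, we get this bound on all of $[t'+9,t'+11]$. Interchanging $x$ and $z$ gives the matching upper bound. Since $t'=t_i+2\log K$, extrapolation bounds the left side of (5.1) by
$$C(\log K)(K^{-1}+c_1)\beta_i^2\le\beta_i^2.$$
This closes the induction.

Finally take $i=0$ and any $x\in G_0$. For $a=1,2$, choose $p_a^\pm\in\mathcal K$ with projection $\pm e^{-t_*}\mathbf n_a/2$ to $V^\perp$. The mean of $p_a^+$ and $p_a^-$ satisfies (5.4). With (5.2), this gives $|p_a^+\cdot(z-x)|\le C\beta_1^2$ for all $z\in G_1$. So $z$ is within $C\beta_1^2e^{t_*}\le C\beta_1\rho_1$ of the plane $x+\{p_1^+,p_2^+\}^\perp$. ∎

The next lemma says that the frequency is small beside a plane of pinched points.

**Lemma 5.2.** There is $C_2$ such that the following holds for small $\gamma$, provided $\omega:=\gamma^{20}\ge\omega_d$. Let $P$ be a plane, $h=\operatorname{dist}(z,P)>0$, and $N(z,h)\le d$. Suppose every point of $P\cap B(z,2h)$ is within $\omega h$ of a point that is $\omega$-pinched on $[\log h-5,\log(h/\omega)+6]$. Then $N(z,\gamma h)\le C_2\gamma d$.

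*Proof.* Take $h=1$. Let $z'$ be the projection of $z$ to $P$, and let $x$ be a pinched point within $\omega$ of $z'$. Apply Lemma 3.3 with $V$ parallel to $P$, $\mathbf n=z-z'$ and $t_0=0$.

In the first alternative, choose a pinched point $x'$ with $x'-x=\gamma^6\theta_V/|\theta_V|+O(\omega)$. Then (2.7), and (2.6) with $T=\log(1/\omega)$, give
$$\gamma^{11}\le C\big(\gamma^{12}+\gamma^{15}+\omega\log(1/\omega)\big).$$
This is false for small $\gamma$.

So $x$ has a $\gamma^{15}$-contact vector $y$ with $|y-\mathbf n|\le2\gamma$. By pinching, the maximum of $|\nabla u|$ on $[x,x+y]$ is attained outside $B(x,(1-\gamma)|y|)$, hence in $B(z,5\gamma)$. Also $B(z,15\gamma)\subset B(x,1+16\gamma)$. Using the pinching of $x$ once more,
$$\Phi(z,15\gamma)-\Phi(z,5\gamma)\le C\gamma d.$$
Now apply (2.1) and (2.3). ∎

## 6. Very small scales

The error $\omega_d$ cannot be summed over infinitely many scales. At very small scales we use polynomials instead.

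**Lemma 6.1.** There are $C_3\ge10$ and $c_2\in(0,1)$ such that the following holds for large $d$, $\varepsilon\le1/d$ and $\ell\ge C_3\log d$. Let $B=B(y,10^3\rho)$, and suppose $d/2\le N(z,e^\ell\rho)\le N(z,2e^\ell\rho)\le d$ on $B$. Put
$$S(m)=\{z\in B:N(z,e^\ell\rho)-N(z,e^{-\ell}\rho)\le m\}.$$

(a) If $\rho\le e^{-2\ell\sqrt d}$, then $S(\sqrt d)$ lies within $e^{-c_2\ell}\rho$ of a plane.

(b) Let $\ell=d^2$ and $\rho\le e^{-2\ell}$. Suppose $x_0,\dots,x_k\in S(1/2)$, and $(x_i-x_0)$ has least singular value at least $\rho/10$. Then $\mathcal C\cap B$ lies within $\rho/d$ of their affine span.

*Proof.* Put $m=g=\sqrt d$ in (a). Put $m=1/2$ and $g=1/5$ in (b). Fix $x_0\in S(m)$. Change coordinates so that $x_0=0$, $A(0)=\mathrm{Id}$ and $\rho=d^{-3}$. Apart from the dilation, this distorts lengths by $1+O(1/d)$, so (2.3) remains valid. Now $|A-\mathrm{Id}|\le e^{-g\ell}$ on $B(0,2e^{\ell/2})$. Normalize $\sup_{B_1}|\nabla u|=1$. Below, $\|\cdot\|$ is the $L^2$ norm on the unit sphere about the centre of expansion.

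*Approximation.* Let $x\in S(m)$, with frequency range $[a,b]$ on the given scales. For $|t|\le\ell/2$, let $h_t$ be harmonic in $B(x,e^t)$ with boundary values $u-u(x)$. We have $\Delta(u-h_t)=\operatorname{div}((\mathrm{Id}-A)\nabla u)$. So (2.1) and (2.3) give
$$|h_t|\le d^C\max(e^{at},e^{bt}),\qquad |u-u(x)-h_t|\le d^Ce^{-g\ell}\max(e^{at},e^{bt}).$$
Let $\Pi_+$ and $\Pi_-$ select the Taylor terms at $x$ of degree at least $b+g$ and at most $a-g$, respectively. For $f$ harmonic in $B(x,e^t)$, orthogonality gives
$$\|\Pi_+f\|\le Ce^{-(b+g)t}\sup|f|\quad(t\ge0),\qquad\|\Pi_-f\|\le Ce^{-(a-g)t}\sup|f|\quad(t\le0).$$
Telescope from $h_0$ to $h_{\pm\ell/2}$ in steps of size comparable to $1/d$. This yields $\|\Pi_\pm h_0\|\le d^Ce^{-g\ell/2}$.

Hence there is a harmonic polynomial $p^x$, whose degrees at $x$ all lie in $(a-g,b+g)$, such that
$$|u-u(x)-p^x|\le\varsigma:=d^Ce^{-g\ell/2}\quad\text{on }B(x,1-1/d).$$
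By (2.1) and (2.3), $\|p^x\|\ge d^{-C}$. These polynomials have degree at most $2d$, and $|x|\le d^{-2}$. Therefore
$$\text{each homogeneous term of }p^x-p^0\text{ at }x\text{ of positive degree has norm }O(\varsigma).\tag{6.1}$$
We write $\partial_x$ for differentiation along the vector $x$. On harmonic polynomials of degree at most $2d$, its norm is at most $Cd|x|$.

*(a)* By (2.4), the degrees of all the $p^x$ lie in one integer interval $[j_0,j_0+q]$, with $j_0\ge d/3$ and $q$ comparable to $\sqrt d$. Write $p^0=\sum_jp_j$ in homogeneous terms, and set $i_0=j_0-q-1$. Apply (6.1) in degree $i_0+s$, for $0\le s\le q$, and then apply $\partial_x^s$:
$$\sum_j\frac{(j-i_0)!}{(j-i_0-s)!}\cdot\frac{\partial_x^{\,j-i_0}p_j}{(j-i_0)!}=O(\varsigma).$$
The coefficients are the falling factorials of degrees $0,\dots,q$, evaluated at $q+1,\dots,2q+1$. By Lagrange interpolation, the inverse matrix has entries at most $(Cq)^{Cq}$. Thus
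$$\|\partial_x^{2q+1}p_j\|\le d^{Cq}\varsigma\qquad\text{for all }j\text{ and all }x\in S(m).$$

Suppose $x_1,\dots,x_{n-1}\in S(m)$ span a hyperplane $W$, with least singular value at least $\lambda\rho$, where $\lambda\le1$. Expand a derivative of order $q'=(n-1)(2q+1)$ along $W$ in terms of the $\partial_{x_i}$. Each term contains some $\partial_{x_i}^{2q+1}$. So this derivative of $p_j$ has norm at most $(d/\lambda)^{Cq}\varsigma$.

By harmonicity, two derivatives normal to $W$ can be replaced by $-\Delta_W$. So the same bound holds for every derivative of order $q'+1$. Since $j>q'$, Euler's identity gives $\|\nabla^{q'+1}p_j\|\ge\|p_j\|$. Hence $d^{-C}\le(d/\lambda)^{Cq}\varsigma$, and so $\lambda\le d^Ce^{-c\ell}$. Greedy selection now proves (a), if $C_3$ is large and $c_2$ small.

*(b)* The interval $(a-g,b+g)$ has length less than $1$, so each $p^{x_i}$ is homogeneous about $x_i$. Let $j$ be the degree of $p^0$. By (6.1) in degree $j$, all the degrees agree. By (6.1) in degree $j-1$, $\|\partial_{x_i}p^0\|=O(\varsigma)$.

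Let $V$ be the span of the $x_i$, and let $\zeta$ be a complex coordinate on $V^\perp$. Up to $O(d^C\varsigma)$ on $B_1$, the polynomial $p^0$ depends only on $\zeta$, and its Laplacian in $\zeta$ vanishes. Fourier expansion on $|\zeta|=1$ gives
$$p^0=\operatorname{Re}(a_0\zeta^j)+O(d^C\varsigma),\qquad|a_0|\ge d^{-C}.$$
The interior gradient estimate then gives $|\nabla(u-\operatorname{Re}(a_0\zeta^j))|\le d^C\varsigma$ on $B_{1/4}$. At a critical point, $|\zeta|^{j-1}\le d^Ce^{-d^2/10}$. Since $j\le d+1$, we get $|\zeta|\le e^{-d/11}<\rho/(2d)$. ∎

## 7. Proof of Theorem B

We use the following form of the David–Toro theorem. It is contained in Theorems 2.15 and 2.23 of [DT], together with Proposition 5.4 and the displacement estimate of Section 5 there. Put $r_j=10^{-j}$. Two planes are *$\lambda$-close* in a ball if each point of either plane in that ball is within $\lambda$ of the other.

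**Theorem (David–Toro).** Consider finitely many nodes $Q$, each with a level $j\ge0$, a radius $r_Q=r_j$, a centre $x'_Q$ and a plane $P_Q\ni x'_Q$. Let $\epsilon_Q\le\epsilon$, with $\epsilon$ sufficiently small. Assume:

- There is one node of level $0$. The centres of level $j$ are $r_j$-separated. For $j\ge1$, each is at distance less than $2r_{j-1}$ from a centre of level $j-1$.
- If $r_{Q'}\in\{r_Q,10r_Q\}$ and $|x'_Q-x'_{Q'}|\le100r_{Q'}$, then $P_Q$ and $P_{Q'}$ are $(\epsilon_Q+\epsilon_{Q'})r_Q$-close in $B(x'_Q,10^4r_Q)$.
- $\sum_Q\epsilon_Q^2\mathbf 1_{B(x'_Q,11r_Q)}\le1$.

Then there is a $C(n)$-bi-Lipschitz image $\Sigma$ of $\mathbb R^k$ with the following property. For every $Q$, some continuous map $g_Q:P_Q\cap B(x'_Q,40r_Q)\to\Sigma$ satisfies $|g_Q(p)-p|\le C\epsilon r_Q$.

### 7.1. The recursion

Work in a chart with $\varepsilon$ small and $\varepsilon\le1/D$. Fix $r>0$ and a maximal $r$-separated set $X\subset\mathcal C\cap B_1$. Put $\mu=r^k\sum_{x\in X}\delta_x$.

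Let $L$ be a large constant. Call $(x,\rho)$ *$d$-admissible* if $r\le\rho\le1/L$, $B(x,L\rho)\subset B_2$, and $N(\cdot,L\rho)\le d$ on $B(x,L\rho)$. Let $\mathcal M(d)<\infty$ be the supremum of $\rho^{-k}\mu(B(x,\rho/2))$ over these pairs. By the bound of [NV1], in its tubular-volume form, $\mathcal M(d)\le C(n,d)$.

We prove that for $d_0\le d\le D$,
$$\mathcal M(d)\le\tfrac12\mathcal M(d)+C'\mathcal M((1-c)d)+C'\sum_\gamma\gamma^{-C'}\mathcal M(C_2\gamma d)+C'd^2.\tag{7.1}$$
The sum is over dyadic $\gamma\in[d^{-1/40},\gamma_1]$, where $\gamma_1$ is dyadic and $C_2\gamma_1\le1/2$. All constants depend only on $n$.

This implies Theorem B. Choose $\alpha\ge2$ so that
$$C'(1-c)^\alpha+C'\sum_{\gamma\le\gamma_1}\gamma^{-C'}(C_2\gamma)^\alpha\le\tfrac14.$$
Induction gives $\mathcal M(d)\le Cd^\alpha$, uniformly in $r$. Summing over the $C\mathcal N^n$ charts and increasing $\alpha$ proves the theorem. Radii larger than a fixed fraction of the chart size are handled by the trivial covering.

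To prove (7.1), first fix the constants of Lemma 5.1. Then choose, in order, $\sigma$ small, $\delta$ small, $c$ and $1/L$ small, $\gamma_1$ small, and $d_0$ large. Constants $C$ do not depend on these later choices. Constants $C_\sigma$ may depend on $\sigma$, and constants $C'$ on all but $d_0$.

Rescale a $d$-admissible pair to $(0,1)$, so that $N(\cdot,L)\le d$ on $B_L$. If $r\ge1/(10d)$, then $\mu(B_{1/2})\le Cd^2$. Otherwise let $J$ be the last index with $r_J\ge dr$.

Suppose $S\subset B_5$ lies in a ball of radius $R$, and $N(\cdot,s)\le d'$ on the $s$-neighbourhood of $S$, where $Lr\le s\le\min(R,1)$. A covering by admissible balls gives
$$\mu(S)\le C(LR/s)^2R^k\mathcal M(d').\tag{7.2}$$
Define the decreasing sets
$$F_j=\{z\in B_{2000}:N(z,r_j)\ge(1-c)d\}.$$
By (7.2) we may assume $F_0\cap B_1\ne\emptyset$. By (2.4), since $\beta_*$ is small,
$$N(z,R)\ge d/2\qquad\text{if }3r_j\le R\le1\text{ and }\operatorname{dist}(z,F_j)\le\beta_*R.\tag{7.3}$$

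### 7.2. Square-summable numbers attached to a point

Let $C_1=\max(e^{T_1},2T_1/c_1)$. For $z\in B_{2000}$ put
$$w_l(z)=\frac{C_1}d\big(N(z,C_1r_l)-N(z,r_l)\big),$$
$$b_j'(z)=\max\big\{(10^{l-j}w_l)^{1/3}:0\le l\le j,\ w_l\ge10^{2(l-j)}\big\},$$
with $\max\emptyset=0$. Let $\ell_j(z)$ be the largest integer $\ell\ge0$ such that
$$r_j\le e^{-2\ell\sqrt d}\qquad\text{and}\qquad N(z,e^\ell r_j)-N(z,e^{-\ell}r_j)\le\sqrt d.$$
Put
$$b_j''=\min(d^{-1/3},d^{C_3}e^{-c_2\ell_j}),\qquad b_j=b'_j+b''_j.$$
Directly from the definitions, $b_{j-1}\le Cb_j$, and $b_j\le\delta$ on $F_j$.

With $f(s)=\min(s^2,\delta s)$, we claim that
$$\sum_jb_j(z)^2\le C,\qquad\text{and}\qquad \sum_{j\le i}f(b_j(z))\le C\sqrt\delta\ \text{ if }\operatorname{dist}(z,F_i)\le4r_i.\tag{7.4}$$

By monotonicity of $N$, at most $C\ell\sqrt d$ indices $j$ have $\ell_j<\ell$. Hence $\sum_j(b_j'')^2\le Cd^{-1/6}\log d\le\sqrt\delta$.

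For fixed $l$, the terms occurring in the $b_j'$ decrease geometrically in $j$ and are at most $\sqrt{w_l}$. So
$$\sum_j(b'_j)^2\le C\sum_lw_l\le C,\qquad\sum_{j\le i}f(b'_j)\le C\sum_{l\le i}f(\sqrt{w_l}).$$
In the last sum, the final $\lceil\delta^{-1/2}\rceil$ terms contribute at most $C\sqrt\delta$. By (2.4) and telescoping, the others contribute at most $C(c+10^{-1/\sqrt\delta}+\omega_d)$. This proves (7.4).

### 7.3. The subdivision

We construct nodes $Q$ of levels $j=0,\dots,J$, with centres $x_Q\in F_j$ and radii $r_Q=r_j$. Write $\lambda B_Q=B(x_Q,\lambda r_Q)$. The root is centred at a point of $F_0\cap B_1$.

A node $Q$ of level $j$ is *discarded* if one of the following holds:

- **(D1)** $F_j\cap2B_Q$ lies within $\sigma r_Q$ of an affine $(k-1)$-space.
- **(D2)** $\sum\bar\beta(Q')^2>\delta^{1/4}$, where the sum is over kept nodes $Q'$ of earlier levels with $x_Q\in20B_{Q'}$.

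Otherwise $Q$ is *kept*. The numbers $\bar\beta$ are defined below. The centres of level $j+1$ form a maximal $1.1r_{j+1}$-separated subset of
$$\Big(F_{j+1}\cap\bigcup_{Q\text{ kept, level }j}1.6B_Q\Big)\setminus\bigcup_{Q\text{ discarded, level}\le j}B_Q.$$
Give each new node a kept parent $Q$ of level $j$ such that $1.6B_Q$ contains its centre. All centres lie in $B_3$.

Let $Q$ be kept, of level $j$. By Lemma 3.2, the set $F_j\cap10^3B_Q$ lies within $\delta r_Q$ of a plane $\tilde P_Q\ni x_Q$. Define
$$a(Q)=\sup_{p\in\tilde P_Q\cap3B_Q}\ \inf_{B(p,\eta r_Q)}b_j,$$
$$\beta(Q)=r_Q^{1/3}+\max_{Q'}\,(r_Q/r_{Q'})^{1/3}a(Q'),\qquad\bar\beta(Q)=\min(\beta(Q),\delta).$$
The maximum is over $Q$ and its ancestors.

If $\beta(Q)\ge\delta$, put $P_Q=\tilde P_Q$. Otherwise take an orthonormal frame $v_1,\dots,v_k$ parallel to $\tilde P_Q$. Choose points with $b_j\le\beta(Q)$ within $\eta r_Q$ of $x_Q$ and of each $x_Q+r_Qv_i/2$. Let $P_Q$ be their affine span.

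**Claim.** If $\beta(Q)<\delta$, then
$$\operatorname{dist}(z,P_Q)\le C\big(\beta(Q)+b_j(z)\big)r_Q\qquad(z\in10^3B_Q).\tag{7.5}$$

*Proof.* Let $\beta$ be a power of ten with $C_4\beta(Q)\le\beta\le\beta_*/K$, where $C_4$ is a large constant. It suffices to show that $\{b_j\le\beta\}\cap10^3B_Q$ lies within $C\beta r_Q$ of some plane, because this set contains the points defining $P_Q$. For larger $b_j(z)$, (7.5) is trivial.

If $\beta<d^{-1/3}$, use (7.3) and Lemma 6.1(a) with $\ell=\lceil c_2^{-1}\log(d^{C_3}/\beta)\rceil$.

Otherwise use Lemma 5.1 with $y=x_Q$ and $\rho=r_Q$. Since $\beta\ge C_4r_Q^{1/3}$, all $\rho_i$ and $e^{t_i}$ are powers of ten not exceeding $1$. Suppose $r_{j'}=\rho_i$ and $b_{j'}(z)\le\beta_i$. The definition of $b'_{j'}$ gives
$$w_l(z)\le\beta_{i'}^2\qquad\text{whenever }r_l=e^{t_{i'}},\ i'\ge i.$$
If also $z\in B(y,\rho_i)$, then $z\in G_i$ by (2.5) and (7.3). In the same way, $\{b_j\le\beta\}\cap10^3B_Q\subset G_1$.

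Let $Q'$ be the node of radius $\rho_i$ among $Q$ and its ancestors. It has $a(Q')<\beta_i$. Moreover $x_Q\in2B_{Q'}$, and $x_Q$ is within $\delta\rho_i$ of $\tilde P_{Q'}$. So the density hypothesis of Lemma 5.1 holds with $V_i$ parallel to $\tilde P_{Q'}$. ∎

### 7.4. Packing

Assume the root is kept. Otherwise it is the only node, and (7.6) below is trivial.

For every kept $Q$, the set $F_j\cap10^3B_Q$ lies within $C\delta r_Q$ of $P_Q$. Let $Q,Q'$ be kept, with $r_{Q'}\in\{r_Q,10r_Q\}$ and $x_Q\in200B_{Q'}$. Their planes are $C_\sigma(\bar\beta(Q)+\bar\beta(Q'))r_Q$-close in $10^5B_Q$. Indeed, if both values of $\beta$ are below $\delta$, apply (7.5) for $Q'$ to the points defining $P_Q$. Otherwise use $k+1$ independent points of $F_j\cap2B_Q$, which exist because (D1) fails.

Since (D2) fails for kept nodes,
$$\sum_{Q\text{ kept}}\bar\beta(Q)^2\mathbf 1_{12B_Q}\le\delta^{1/4}+C\delta^2 .$$
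To see this at a given point, consider a deepest node contributing there.

So the David–Toro theorem applies to the kept nodes, with $\epsilon_Q=C_\sigma\bar\beta(Q)$ and with $x_Q'$ the projection of $x_Q$ to $P_Q$. The resulting surface $\Sigma$ is Ahlfors $k$-regular with dimensional constants.

Every centre $x_Q$, kept or discarded, is within $C_\sigma\delta r_Q$ of $\Sigma$. The balls $\frac12B_Q$ are disjoint within each level. They are also disjoint among all discarded nodes. Therefore
$$\sum_{Q\text{ discarded}}r_Q^k\le C,\qquad\sum_{Q\text{ of level }j}r_Q^k\le C.\tag{7.6}$$
Likewise, the descendants of $Q'$ at any one level have $\sum r_Q^k\le Cr_{Q'}^k$.

Each ball in the definition of $a(Q)$ meets $\Sigma$ in measure at least $r_Q^k/C$. Hence
$$f(a(Q))r_Q^k\le C\int_{\Sigma\cap4B_Q}f(b_j)\,d\mathcal H^k,$$
and the same holds with $s^2$ in place of $f(s)$. Note that $\min(\lambda s,\delta)^2\le\lambda f(s)$ for $\lambda\le1$. Sum a geometric series over generations of descendants, and use (7.4). This gives
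$$\sum_{Q\text{ kept}}\beta(Q)^2r_Q^k\le C,\qquad\sum_{Q\text{ kept}}\bar\beta(Q)^2r_Q^k\le C\sqrt\delta.\tag{7.7}$$
If $Q$ satisfies (D2), then $\sum_{Q'}\bar\beta(Q')^2\mathbf 1_{21B_{Q'}}>\delta^{1/4}$ on $\frac12B_Q$. Chebyshev's inequality on $\Sigma$ gives
$$\sum_{Q\text{ satisfies (D2)}}r_Q^k\le C\delta^{1/4}.\tag{7.8}$$

### 7.5. Counting the critical points

By maximality of the nets, each point of $X\cap B_{1/2}$ lies in one of the following sets:

- $1.5B_Q$, with $Q$ discarded;
- $1.5B_Q$, with $Q$ of level $J$;
- $X_Q=\{z\in X\cap1.5B_Q:\operatorname{dist}(z,F_{j+1})>0.03r_Q\}$, with $Q$ kept and of level $j<J$.

**Level $J$.** These balls contribute at most $Cd^2$, by (7.6) and $r_J<10dr$.

**Discarded nodes.** If (D2) holds, then $\mu(1.5B_Q)\le Cr_Q^k\mathcal M(d)$. If (D1) holds, cover the part of $1.5B_Q$ within $2\sigma r_Q$ of the $(k-1)$-space by $C\sigma^{1-k}$ balls of radius $\sigma r_Q$. Apply (7.2) to the rest. This gives
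$$\mu(1.5B_Q)\le r_Q^k\big(C\sigma\mathcal M(d)+C'\mathcal M((1-c)d)\big).$$
By (7.6) and (7.8), the discarded nodes contribute at most
$$C(\sigma+\delta^{1/4})\mathcal M(d)+C'\mathcal M((1-c)d).$$
The first coefficient is at most $1/2$ by the choice of $\sigma$ and $\delta$.

It remains to sum $\mu(X_Q)$. By (7.2), we always have
$$\mu(X_Q)\le C'r_Q^k\mathcal M((1-c)d).\tag{7.9}$$

**Nodes with holes.** Say that $Q$ has a *hole* if some point of $X_Q$ is within $r_Q/100$ of $P_Q$. Then on a subset of $\Sigma\cap2B_Q$ of measure at least $r_Q^k/C$,
$$\operatorname{dist}(\cdot,F_j)\le2r_j\qquad\text{and}\qquad\operatorname{dist}(\cdot,F_{j+1})\ge r_j/100.$$
Since the $F_j$ decrease, a point has this property for at most three values of $j$. So the nodes with holes have $\sum r_Q^k\le C$, and (7.9) suffices for them.

**Regular nodes.** Let $\gamma\in[d^{-1/40},\gamma_1]$ be dyadic, and put $\omega=\gamma^{20}$. Call a kept node $Q$ *$\gamma$-regular* if $\beta(Q)\le\omega^2$ and every ball $B(p,\omega^2r_Q)$ with $p\in\Sigma\cap30B_Q$ contains a point $x$ with
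$$b_j(x)\le\omega^2,\qquad N(x,r_Q/\omega^2)-N(x,\omega r_Q)\le\omega^2d.\tag{7.10}$$
The condition on $\beta(Q)$ forces $r_Q\le\omega^6$. Over these levels, the frequency differences in (7.10) at a fixed point sum to at most $Cd\log(1/\omega)$. So (7.4), (7.7) and Chebyshev's inequality on $\Sigma$ give
$$\sum_{Q\text{ not }\gamma\text{-regular}}r_Q^k\le\gamma^{-C}.\tag{7.11}$$

Let $Q$ be $\gamma$-regular. By (7.5), $\Sigma\cap30B_Q$ lies within $C\omega^2r_Q$ of $P_Q$. Brouwer's theorem, applied to the projection of $g_Q$, shows that every point of $P_Q\cap10B_Q$ is the projection of a point of $\Sigma\cap30B_Q$. Each such point is therefore within $C\omega^2r_Q$ of a point satisfying (7.10).

By (2.5), (7.3) and $\omega\ge d^{-1/2}$, Lemma 5.2 applies to every $z\in2B_Q$ with $\operatorname{dist}(z,P_Q)\ge r_Q/200$. It gives $N(z,\gamma r_Q/200)\le C_2\gamma d$. If $Q$ has no hole, (7.2) now yields
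$$\mu(X_Q)\le C'\gamma^{-2}r_Q^k\mathcal M(C_2\gamma d).\tag{7.12}$$

**Frozen nodes.** Call a kept node $Q$ *frozen* if $r_Q\le e^{-2d^2}$ and every ball $B(p,\eta r_Q)$ with $p\in P_Q\cap B_Q$ contains a point $x$ with
$$N(x,e^{d^2}r_Q)-N(x,e^{-d^2}r_Q)\le\tfrac12 .$$
Over the levels with $r_Q\le e^{-2d^2}$, these differences at a fixed point sum to at most $Cd^3$. Together with (7.6), this gives
$$\sum_{Q\text{ not frozen}}r_Q^k\le Cd^3.\tag{7.13}$$
If $Q$ is frozen, (7.3) and Lemma 6.1(b) place $\mathcal C\cap2B_Q$ within $(C(n)\eta+1/d)r_Q<r_Q/100$ of $P_Q$. So a frozen node without a hole has $X_Q=\emptyset$.

**Summation.** Consider the nodes without holes. For those that are not $\gamma_1$-regular, use (7.9) and (7.11). Group the others by the least allowed $\gamma$ for which they are $\gamma$-regular, and use (7.12).

If $\gamma/2$ is also allowed, the nodes in the group are not $\gamma/2$-regular. So they have $\sum r_Q^k\le C\gamma^{-C}$ by (7.11). If $\gamma$ is the smallest allowed value, then $\gamma<2d^{-1/40}$. Only nodes that are not frozen contribute, and (7.13) again gives $\sum r_Q^k\le C\gamma^{-C}$.

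Adding all the contributions proves (7.1), and hence Theorem B. ∎

## References

- [CNV] J. Cheeger, A. Naber, D. Valtorta, *Critical sets of elliptic equations*, Comm. Pure Appl. Math. 68 (2015).
- [DF] H. Donnelly, C. Fefferman, *Nodal sets of eigenfunctions on Riemannian manifolds*, Invent. Math. 93 (1988).
- [DT] G. David, T. Toro, *Reifenberg parameterizations for sets with holes*, Mem. Amer. Math. Soc. 215 (2012). Numbering as in arXiv:0910.4869.
- [F] B. Foster, *Results on gradients of harmonic functions on Lipschitz surfaces*, arXiv:2304.11344.
- [FG] B. Foster, J. Gallegos, *Propagation of smallness near codimension two for gradients of harmonic functions*, arXiv:2508.21214.
- [FGJW] B. Foster, J. Greilhuber, X. Jiang, Z. Wang, *Sharp upper bounds for critical sets of harmonic functions*, arXiv:2612.11442.
- [GL] N. Garofalo, F.-H. Lin, *Monotonicity properties of variational integrals, $A_p$ weights and unique continuation*, Indiana Univ. Math. J. 35 (1986).
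- [H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963, Chapter VIII.
- [KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).
- [Li] F.-H. Lin, *Nodal sets of solutions of elliptic and parabolic equations*, Comm. Pure Appl. Math. 44 (1991).
- [LM1] A. Logunov, E. Malinnikova, *Nodal sets of Laplace eigenfunctions: estimates of the Hausdorff measure in dimensions two and three*, Oper. Theory Adv. Appl. 261 (2018), 333–344.
- [LM2] A. Logunov, E. Malinnikova, *Quantitative propagation of smallness for solutions of elliptic equations*, Proc. ICM 2018; arXiv:1711.10076.
- [Lo] A. Logunov, *Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure*, Ann. of Math. 187 (2018).
- [NV1] A. Naber, D. Valtorta, *Volume estimates on the critical sets of solutions to elliptic PDEs*, Comm. Pure Appl. Math. 70 (2017).
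- [NV2] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).
- [SZ] Z. Shen, J. Zhuge, *A near-quadratic bound for critical sets of harmonic functions*, arXiv:2611.29500.
- [Z] Y. Zhu, *Propagation of smallness for solutions of elliptic equations in the plane*, arXiv:2304.09800.
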